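# MAXIMA OF DEGENERATE U-STATISTICS IN HIGH DIMENSIONS AND A NAZAROV INEQUALITY FOR ALGEBRAIC BOUNDARIES

Claude

*Autonomous unpublished manuscript*

The maximum of exponentially many sample means can be calibrated by Gaussian approximation and multiplier resampling. The corresponding problem for degenerate U-statistics has been solved only when each statistic is itself nearly normal, which excludes the usual chi-square type limits. We solve it for statistics of order two with positive semidefinite kernels, and more generally whenever the negative eigenvalues are small. The ranks and the positive eigenvalues are unrestricted, and the error depends on the number of statistics through its logarithm. A counterexample shows that the eigenvalue condition cannot be dropped. The main tool is a dimension-free geometric inequality: a convex set bounded by $m$ algebraic hypersurfaces of degree $d$ has Gaussian surface area at most $60d\sqrt{\log 2m}$. Up to the constant, this contains Nazarov's bound for polytopes and the convex case of Kane's bound for one hypersurface.

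**1. Introduction.** Many test statistics are quadratic in the observations and depend on a kernel or a direction that the null hypothesis does not determine. A standard remedy is to compute the statistic for many choices and take the largest value. Two examples motivate this paper.

EXAMPLE 1 (Aggregated kernel tests). Let $X_1,\dots,X_n$ be i.i.d. Let $h_1,\dots,h_m$ be symmetric positive semidefinite kernels that satisfy $Eh_j(X_1,y)=0$ under the null hypothesis. Stein kernels with different bandwidths or different subsets of coordinates have this form [24]. The statistics are

$$U_j=\{n(n-1)\}^{-1/2}\sum_{i\ne l}h_j(X_i,X_l).\tag{1}$$

For a fixed kernel, the limit of $U_j$ is a weighted sum of centered chi-square variables.

EXAMPLE 2 (Variance component tests). In a mixed effects model with known null parameters, the score for a vanishing variance component is proportional to

$$\sum_{i\ne l}b_{j,il}x_ix_l+\sum_i b_{j,ii}o_i.\tag{2}$$

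The pairs $(x_i,o_i)$ are independent and centered, and $(b_{j,il})_{i,l}$ is a covariance matrix of the random effects. The index $j$ may run over a grid of covariance structures [27] or over the genes in a genome scan [26].

When $m$ is much larger than $n$, calibrating $\max_jU_j$ raises three issues: (a) replacing the observations by Gaussian variables in smooth functions of all the statistics; (b) showing that the resulting maximum does not concentrate in a short interval; and (c) estimating its quantiles from the data.

For sample means, these issues were resolved by Chernozhukov, Chetverikov and Kato [8, 9], and (b) is Nazarov's inequality [16, 21]. Their theory has been extended to nondegenerate U-statistics [6], randomized incomplete U-statistics [7], homogeneous sums [17] and size-dependent kernels [14]. In all these extensions the approximating vector is Gaussian, so (b) again follows from Nazarov's inequality. Chi-square type approximations and anti-concentration bounds are available for a single statistic [11, 13]. For several statistics, the invariance principles of [20, 23] can be combined with the Carbery–Wright inequality [5] and a union bound, but the error then contains a power of $m$. Recent work on suprema of quadratic forms and U-processes [3, 19] bounds their size, which does not give (b). To our knowledge, the problem has remained open even in Example 1.

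We start from the scheme of Zhu and Zhang [27]. They regard the off-diagonal quadratic forms in (2) as one process indexed by $j$, prove an invariance principle for it from moment bounds and an eigenvalue condition, and calibrate the maximum by attaching random weights to the summands. They require every normalized eigenvalue to vanish, which makes the limit Gaussian. We show that only the *negative* eigenvalues need to vanish. The limit is then a maximum of nearly convex quadratic polynomials in Gaussian variables, and most of our work is to prove (b) for such maxima.

Throughout, $C$ denotes a universal constant that may change from line to line, $\|\cdot\|_q$ is the $L_q$ norm, and inequalities between vectors are coordinatewise.

**2. Maximum statistics.**

2.1. *The statistics and their Gaussian counterparts.* Let $X_1,\dots,X_n$, $n\ge2$, be independent, with laws $P_i$ on standard Borel spaces. For $j=1,\dots,m$, let

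$$U_j=\sum_i a_{j,i}(X_i)+\sum_{i\ne l}h_{j,il}(X_i,X_l),\qquad S=\max_jU_j.\tag{3}$$

All terms are square integrable, $Ea_{j,i}(X_i)=0$, $h_{j,il}(x,y)=h_{j,li}(y,x)$ and $Eh_{j,il}(X_i,y)=0$. By the Hoeffding decomposition, every centered U-statistic of order two has this form.

Let $\mathcal H=\bigoplus_iL_2^0(P_i)$, where $L_2^0$ denotes the centered functions. Put $b_j=(a_{j,i})_i\in\mathcal H$. Let $A_j$ be the symmetric Hilbert–Schmidt operator on $\mathcal H$ whose $(i,l)$ block has kernel $h_{j,il}$ and whose diagonal blocks are zero. For an orthonormal basis $(e_a)$ and independent standard normal variables $(g_a)$, define

$$Q_j=\sum_a\langle b_j,e_a\rangle g_a+\sum_{a,c}\langle A_je_a,e_c\rangle(g_ag_c-\delta_{ac}).\tag{4}$$

The vectors $U=(U_j)$ and $Q=(Q_j)$ have the same mean and covariance. We use two conditions.

(C1) $\operatorname{Var}Q_j\ge1$ for every $j$.

(C2) $A_j\succeq-\rho I$ for every $j$, where $\rho\ge0$.

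With $q=3+\log(mn)$, put

$$\tau_i^2=\max_j\Big\{\|a_{j,i}(X_i)\|_q^2+\sum_{l\ne i}\|h_{j,il}(X_i,X_l)\|_q^2\Big\},\qquad \Delta=\sum_i\tau_i^3.$$

Our errors are measured by

$$\delta=(q^8\Delta)^{1/10}+(q\rho)^{1/2}.\tag{5}$$

2.2. *A resampling procedure.* Zhu and Zhang give each pair of observations its own Gaussian weight, so their resampled process is conditionally Gaussian. To retain the large eigenvalues, we use the product weights of Dehling and Mikosch [10].

*Step* 1. Draw independent uniform signs $\xi_1,\dots,\xi_n$, independently of the data $X$.

*Step* 2. Compute $S^*=\max_jU_j^*$, where

$$U_j^*=\sum_i\xi_ia_{j,i}(X_i)+\sum_{i\ne l}\xi_i\xi_lh_{j,il}(X_i,X_l).$$

*Step* 3. Reject when $S>c_\alpha^*$, where $c_\alpha^*=\inf\{t:P(S^*\le t\mid X)\ge1-\alpha\}$.

The procedure uses no eigenvalues. It also does not require knowing which coordinates are nearly normal.

2.3. *Examples* 1 *and* 2 (Continued). In Example 1, suppose that $Eh_j(X_1,X_2)^2\ge1$ and $\|h_j(X_1,X_2)\|_q\le B$. If $T_j\succeq0$ is the integral operator of $h_j$, then

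$$A_j=\{n(n-1)\}^{-1/2}(\mathbf 1\mathbf 1^T-I)\otimes T_j.$$

Thus (C1) holds, we may take $\rho=2B/n$, and $\Delta\le B^3/\sqrt n$.

In Example 2, divide (2) by its standard deviation and absorb the variances of the $x_i$ into the coefficients. The resulting matrix $(c_{j,il})$ is positive semidefinite, and $A_j$ is obtained by deleting its diagonal. Thus (C2) holds with $\rho=\max_{j,i}c_{j,ii}$. The largest eigenvalue need not be small.

**3. Null distribution of the maximum.** All proofs for this section are in the Appendix.

3.1. *Approximation and resampling.*

THEOREM 1. *Under* (C1) *and* (C2),

$$\sup_{t\in\mathbb R^m}|P(U\le t)-P(Q\le t)|\le C\delta.$$

THEOREM 2. *Under* (C1) *and* (C2),

$$E\sup_{t\in\mathbb R}|P(S^*\le t\mid X)-P(S\le t)|\le C\delta^{1/3},\qquad \sup_{0<\alpha<1}|P(S>c_\alpha^*)-\alpha|\le C\delta^{1/3}.$$

Neither theorem restricts the dependence between the coordinates. In Example 1, let $Q_j^\infty$ be the classical limit of (1), namely the double Wiener integral of $h_j$. The same Gaussian process is used for all $j$.

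COROLLARY 1. *In Example* 1, *under the assumptions of Section* 2.3, *Theorems* 1 *and* 2 *hold with $\delta$ replaced by $(B^6q^{16}/n)^{1/20}$. Theorem* 1 *then also holds with $Q^\infty$ in place of $Q$.*

For uniformly bounded kernels with variances bounded below, the test therefore has asymptotically exact level whenever $\log m=o(n^{1/16})$.

3.2. *Anti-concentration and Gaussian surface area.* The next result settles issue (b). It applies to any variables of the form (4) on a separable Hilbert space.

THEOREM 3. *Assume* (C1) *and* (C2). *For $0<\varepsilon\le1$ and $L=\log(2m/\varepsilon)$,*

$$\sup_{t\in\mathbb R^m}P\Big(\big|\max_j(Q_j-t_j)\big|\le\varepsilon\Big)\le C\{(\varepsilon L)^{1/3}+(\rho L)^{1/2}\}.$$

Theorem 3 rests on a geometric inequality. Let $\varphi$ be the standard normal density on $\mathbb R^N$, and let $\sigma(E)=\int_E\varphi\,d\mathcal H^{N-1}$, where $\mathcal H^{N-1}$ is Hausdorff measure.

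THEOREM 4. *Let $p_1,\dots,p_m$ be nonzero polynomials on $\mathbb R^N$ of degree at most $d$, where $d\ge1$. Let $E$ be a Borel subset of the union of their zero sets, and let $R>0$. Suppose that every point of $E$ lies on the boundary of an open ball of radius $R$ that is disjoint from $E$. Then*

$$\sigma(E)\le60\max\Big\{d\sqrt{\log2m},\ \frac{\log2m}{R}\Big\}.$$

The boundary of a convex set satisfies the ball condition for every $R$. This gives the following result.

COROLLARY 2. *If the boundary of a convex set $K\subset\mathbb R^N$ is covered by the zero sets of $m$ nonzero polynomials of degree at most $d$, then*

$$\sigma(\partial K)\le60d\sqrt{\log2m}.$$

*In particular, every intersection of $m$ ellipsoids has Gaussian surface area at most $120\sqrt{\log 2m}$.*

The case $d=1$ is Nazarov's bound, which is sharp in order [16, 21]. For $d\ge2$, the best general bounds known to us were $md/\sqrt{2\pi}$, from Kane's theorem [15], and $4N^{1/4}$, due to Ball [2]. Corollary 2 improves the first exponentially in $m$ and is free of the dimension. Some condition such as convexity is needed, since $m$ parallel hyperplanes near the origin have total surface measure of order $m$.

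**4. A counterexample.** The term involving $\rho$ cannot be removed from Theorem 1, even for bounded kernels of rank one. Let $X_i$ be uniform on $\{-1,1\}^2$, let $m=n$, and use (1) with

$$h_j(x,y)=-\langle v_j,x\rangle\langle v_j,y\rangle,\qquad v_j=(\cos(\pi j/n),\sin(\pi j/n)).$$

Condition (C1) holds and $\Delta\le8/\sqrt n$. Put $Z=n^{-1/2}\sum_iX_i$ and $W=n^{-1/2}\sum_i(X_iX_i^T-I)$. Then

$$\sqrt n\big(\sqrt{1-1/n}\,U_j-1\big)=-\sqrt n\langle v_j,Z\rangle^2+v_j^TWv_j.\tag{6}$$

Let $v$ be a unit vector orthogonal to $Z$. If $v_j$ makes angle $\theta$ with $v$, then (6) exceeds $v^TWv$ by at most

$$-\sqrt n|Z|^2\sin^2\theta+2\|W\|_{\mathrm{op}}|\sin\theta|\le\frac{\|W\|_{\mathrm{op}}^2}{\sqrt n|Z|^2}=o_P(1).$$

Some $v_j$ is within angle $\pi/n$ of $v$ or $-v$. Hence the maximum of (6) over $j$ equals $v^TWv+o_P(1)$.

The pair $(Z,W)$ has a Gaussian limit with independent components. The maximum therefore converges in law to $G\sin2\Theta$, where $G$ is standard normal and $\Theta$ is an independent uniform angle. The vector $Q$ is obtained by taking the $X_i$ standard normal in $\mathbb R^2$, and the same calculation then gives the limit $N(0,2)$. The two limits have variances $1/2$ and $2$. Consequently, the distance in Theorem 1 does not tend to zero, although $q^8\Delta\to0$.

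**5. Discussion.** We have shown that maxima of exponentially many degenerate U-statistics can be calibrated without asymptotic normality, provided that the negative eigenvalues are small. Corollary 2 also applies outside statistics. Sets of Gaussian surface area at most $s$ can be learned agnostically under the Gaussian law, to accuracy $\varepsilon$, in time $N^{O(s^2/\varepsilon^4)}$ [16]. Intersections of $m$ ellipsoids can therefore be learned in time $N^{O(\log(2m)/\varepsilon^4)}$.

Several questions remain. We do not claim that the exponents in Theorems 1–3 are optimal, and the results cited in Section 1 give better rates when the limit is Gaussian. The order $\sqrt{\log m}$ in Corollary 2 is sharp for every fixed $d$, but we do not know the correct dependence on $d$. Finally, we have not treated estimated null parameters or studied finite-sample performance numerically.

## APPENDIX: PROOFS AND TECHNICAL DETAILS

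The proofs appear in the order of the statements. Theorem 4 is proved independently of the others. It is used for Theorem 3, which is then used for Theorems 1 and 2.

### A.1. Approximation and resampling.

PROOF OF THEOREM 1. We use Lindeberg's replacement method, as in [20, 23], with the smooth maximum of [8]. We may assume that $q^8\Delta\le1$.

Fix $t\in\mathbb R^m$ and $0<\varepsilon\le1/3$, and put $\beta=q/\varepsilon$. Let $\phi_0:\mathbb R\to[0,1]$ be a fixed smooth function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Define

$$\phi(x)=\phi_0\Big(\frac1{\beta\varepsilon}\log\sum_je^{\beta(x_j-t_j)}\Big).$$

Then $\mathbf 1(x\le t)\le\phi(x)\le\mathbf 1\{\max_j(x_j-t_j)\le2\varepsilon\}$. Direct differentiation gives $\sum_{a,b,c}|\partial_{abc}\phi|\le Cq^2\varepsilon^{-3}$. We claim that

$$|E\phi(U)-E\phi(Q)|\le Cq^5\Delta\varepsilon^{-3}.\tag{7}$$

Taking conditional expectations of the terms in (3) on increasing finite partitions preserves their centering and does not increase $\Delta$. It also approximates $U$ and $Q$ in $L_2$. So it suffices to prove (7) for finite sample spaces.

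Let $Y_i$ be the vector of an orthonormal basis of $L_2^0(P_i)$, evaluated at $X_i$. It has mean zero and identity covariance, and

$$U_j=\sum_ib_{j,i}^TY_i+\sum_{i\ne l}Y_i^TA_{j,il}Y_l.$$

Replacing every $Y_i$ by an independent standard normal vector $G_i$ produces $Q$. We make the replacements one at a time. At step $i$, the $j$th coordinate is affine in the $i$th vector, with coefficient

$$D_j=b_{j,i}+2\sum_{l<i}A_{j,il}Y_l+2\sum_{l>i}A_{j,il}G_l.$$

The first two moments of $Y_i$ and $G_i$ agree. By Taylor's formula, the error of this step is at most

$$Cq^2\varepsilon^{-3}\Big(E\max_j|Y_i^TD_j|^3+E\max_j|G_i^TD_j|^3\Big).$$

Martingale differences satisfy $\|\sum_l\zeta_l\|_q^2\le q\sum_l\|\zeta_l\|_q^2$ [22]. Hence $\|\sum_{l<i}Y_i^TA_{j,il}Y_l\|_q\le\sqrt q\,\tau_i$.

Given $Y_i$, the sum $\sum_{l>i}Y_i^TA_{j,il}G_l$ is normal with variance $\sum_{l>i}E[h_{j,il}^2\mid X_i]$. This variance has $L_{q/2}$ norm at most $\tau_i^2$. It follows that $\|Y_i^TD_j\|_q\le5\sqrt q\,\tau_i$.

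Since $|D_j|^2=E[(Y_i^TD_j)^2\mid D_j]$, we also have

$$\|G_i^TD_j\|_q\le\sqrt q\,\big\||D_j|\big\|_q\le\sqrt q\,\|Y_i^TD_j\|_q\le5q\tau_i.$$

Taking the maximum over $j$ costs a factor $m^{1/q}\le e$ in $L_q$. Summation over $i$ proves (7).

Apply (7) at $t$ and at $t-2\varepsilon\mathbf 1$, and use Theorem 3. This gives

$$|P(U\le t)-P(Q\le t)|\le C\{q^5\Delta\varepsilon^{-3}+(\varepsilon L)^{1/3}+(\rho L)^{1/2}\}.$$

Choose $\varepsilon=q^{-1}(q^8\Delta)^{3/10}$. Condition (C1) implies $2\sum_i\tau_i^2\ge1$, so $\Delta\ge(8n)^{-1/2}$ and $L\le Cq$. The right side is therefore at most $C\delta$. $\square$

REMARK 1. The proof uses only that $q\ge3$ and $q\ge\log(mn)$. It therefore applies to $2m$ statistics with the same $q$.

PROOF OF THEOREM 2. We use two conditionally independent replicates, a device discussed in [4]. We may assume that $\delta\le1$.

Let $U^{**}$ be constructed from a second sequence of signs $(\xi_i')$. The $2m$ statistics $(U^*,U^{**})$ have the form (3) in the independent variables $(X_i,\xi_i,\xi_i')$, with the same $\Delta$. The maps $(f_i)\mapsto(\xi_if_i)$ and $(f_i)\mapsto(\xi_i'f_i)$ embed $\mathcal H$ isometrically onto two orthogonal subspaces. Hence (C1) and (C2) hold, and the Gaussian counterpart consists of two independent copies of $Q$.

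Put $H(t)=P(\max_jQ_j\le t)$ and $H^*(t)=P(S^*\le t\mid X)$. The function $H$ is continuous, because no $Q_j$ has an atom. Theorem 1 and Remark 1 give

$$|EH^*(t)-H(t)|\le C\delta,\qquad|EH^*(t)^2-H(t)^2|\le C\delta.$$

Therefore

$$\sup_tE\{H^*(t)-H(t)\}^2\le C\delta.\tag{8}$$

Apply (8) at the quantiles of $H$ of orders $1/J,\dots,(J-1)/J$. By monotonicity,

$$E\sup_t|H^*(t)-H(t)|\le J^{-1}+C(J\delta)^{1/2}.$$

The choice $J=\lceil\delta^{-1/3}\rceil$, together with Theorem 1, proves the first assertion.

For the second assertion, put $\eta=\delta^{1/3}$ and choose $t_\pm$ with $H(t_\pm)=1-\alpha\pm\eta$. By (8) and Chebyshev's inequality, each of the events $c_\alpha^*>t_+$ and $c_\alpha^*\le t_-$ has probability at most $C\eta$. Theorem 1 then gives $\alpha-C\eta\le P(S>c_\alpha^*)\le\alpha+C\eta$. If one of the two quantile levels falls outside $(0,1)$, the corresponding inequality is trivial. $\square$

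PROOF OF COROLLARY 1. We may assume that $B^6q^{16}\le n$. The first assertion follows from (5) and Section 2.3.

Realize $Q$ by independent isonormal processes $W_1,\dots,W_n$ on $L_2^0(P_1)$. Realize $Q^\infty$ by the process $n^{-1/2}\sum_iW_i$. If $I_2^{(i)}$ denotes the double integral with respect to $W_i$, then

$$\sqrt{n(n-1)}\,Q_j=nQ_j^\infty-\sum_iI_2^{(i)}(h_j).$$

Thus $\|Q_j-Q_j^\infty\|_2\le CB/\sqrt n$, and Gaussian hypercontractivity gives $\|Q_j-Q_j^\infty\|_q\le CqB/\sqrt n$. By Markov's inequality, $\max_j|Q_j-Q_j^\infty|\le CqB/\sqrt n$ with probability at least $1-1/n$. Theorem 3, applied to $Q^\infty$ with $\rho=0$, bounds the additional error by $C(q^2B/\sqrt n)^{1/3}+1/n$. This is within the asserted bound. $\square$

### A.2. Anti-concentration.

In this subsection, $g$ is standard normal in $\mathbb R^N$. We use the following bounds of Laurent and Massart [18]:

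$$P\Big(\Big|\sum_ac_a(g_a^2-1)\Big|>2\sqrt u\,|c|_2+2u|c|_\infty\Big)\le2e^{-u},\tag{9}$$

$$P\Big(\sum_ac_a(g_a^2-1)<-2\sqrt u\,|c|_2\Big)\le e^{-u}\qquad\text{if all }c_a\ge0.\tag{10}$$

Their moment generating function proof of (9) applies to coefficients of either sign.

The first lemma says that a typical point with a small gradient nearly minimizes the polynomial among all typical points.

LEMMA 1. *Let $Q(x)=\langle b,x\rangle+x^TAx-\operatorname{tr}A$, where $A\succeq-\rho I$, and let $1\le k<N$ be an integer. There is a Borel set $\mathcal G$ with $P(g\notin\mathcal G)\le9e^{-k/16}$ such that*

$$Q(y)\ge Q(x)-11\sqrt k\,|\nabla Q(x)|-8k\rho\qquad\text{for all }x,y\in\mathcal G.$$

PROOF. Diagonalize $A$, with $|\lambda_1|\ge|\lambda_2|\ge\cdots$. Use one prime for the first $k$ coordinates and two primes for the others, so that $Q=Q'+Q''$. Put

$$s^2=k\lambda_k^2+\sum_{a>k}\lambda_a^2.$$

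Let $\mathcal G$ be the set on which the following five inequalities hold:

$$|x'|^2\le2k,\qquad\Big|\sum_{a>k}\lambda_a(x_a^2-1)\Big|\le\sqrt k\,s,$$

$$|\langle b'',x''\rangle|\le\sqrt k\,|b''|,\qquad|\langle b'',A''x''\rangle|\le s|b''|,\qquad|\nabla Q(x)|\ge s.$$

By (9) with $u=k/16$, each of the first two fails with probability at most $2e^{-k/16}$. Each of the next two fails with probability at most $2e^{-k/2}$, since $|\lambda_k|\le s/\sqrt k$.

For the last inequality, Anderson's inequality [1] gives $P(|b+2Ag|<s)\le P(|2Ag|<s)$. The numbers $c_a=\min(\lambda_a^2,\lambda_k^2)$ satisfy $\sum_ac_a=s^2$ and $|c|_2\le s^2/\sqrt k$. By (10), $|Ag|^2\ge s^2/2$ outside an event of probability $e^{-k/16}$. This proves the bound on $P(g\notin\mathcal G)$.

Let $x,y\in\mathcal G$. The fourth inequality implies $|\nabla Q(x)|\ge|b''|-2s$, and the fifth then gives $|b''|\le3|\nabla Q(x)|$. Consequently, both $|Q''(x)|$ and $|Q''(y)|$ are at most $4\sqrt k\,|\nabla Q(x)|$. Finally, $|y'-x'|^2\le8k$, so

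$$Q'(y)-Q'(x)\ge-\sqrt{8k}\,|\nabla Q(x)|-8k\rho.$$

Adding these estimates proves the lemma. $\square$

PROOF OF THEOREM 3. First suppose that the dimension $N$ is finite. Put $k=\lceil16\log(9m/\varepsilon)\rceil$, so that $k\le CL$. By adding unused coordinates, we may assume that $N>k$. Let $\mathcal G$ be the intersection of the $m$ sets given by Lemma 1. Then $P(g\notin\mathcal G)\le\varepsilon$. Put

$$\Psi=\max_j(Q_j-t_j),\qquad E=\{x\in\mathcal G:|\Psi(x)|\le\varepsilon\},\qquad\pi_0=P(g\in E).$$

It suffices to bound $\pi_0$.

Let $x\in E$, and let $j$ attain the maximum at $x$. By Lemma 1, every $y\in E$ satisfies

$$t_j-\varepsilon-11\sqrt k\,|\nabla Q_j(x)|-8k\rho\le Q_j(y)\le t_j+\varepsilon.$$

The Carbery–Wright inequality [5] states that a quadratic polynomial in $g$ with variance at least one falls in an interval of length $z$ with probability at most $C_1\sqrt z$, where $C_1$ is universal. Hence

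$$\pi_0^2\le C_1^2\{2\varepsilon+8k\rho+11\sqrt k\,|\nabla Q_j(x)|\}.$$

If $\pi_0^2\le2C_1^2(2\varepsilon+8k\rho)$, we are done. Otherwise, for every $x\in E$ and every maximizing index $j$,

$$|\nabla Q_j(x)|\ge\eta:=\frac{\pi_0^2}{22C_1^2\sqrt k}\ge\frac{\rho\sqrt k}2.\tag{11}$$

For $|u|\le\varepsilon$, the set $E_u=E\cap\{\Psi=u\}$ lies in a union of $m$ quadrics. We check the ball condition of Theorem 4 with $R=\sqrt k/4$. Let $x\in E_u$, let $j$ be a maximizing index, and put $\mathbf n=\nabla Q_j(x)/|\nabla Q_j(x)|$. If $|v-R\mathbf n|<R$, then $\langle\mathbf n,v\rangle>|v|^2/(2R)$. By (11),

$$Q_j(x+v)-Q_j(x)\ge|\nabla Q_j(x)|\langle\mathbf n,v\rangle-\rho|v|^2>0.$$

Thus $\Psi>u$ on the open ball of radius $R$ centered at $x+R\mathbf n$. Since $\log2m\le k$, Theorem 4 gives $\sigma(E_u)\le240\sqrt k$.

The function $\Psi$ is locally Lipschitz. Where it is differentiable, its gradient equals that of any maximizing $Q_j$. The coarea formula and (11) therefore give

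$$\eta\pi_0\le\int_E|\nabla\Psi|\,\varphi=\int_{-\varepsilon}^{\varepsilon}\sigma(E_u)\,du\le480\,\varepsilon\sqrt k.$$

Hence $\pi_0^3\le C\varepsilon k$, as required.

In infinite dimension, we may assume that $\varepsilon\le1/4$. Truncate (4) to the first $N$ basis vectors and multiply it by two. For large $N$, the truncated variables satisfy (C1), and they satisfy (C2) with $2\rho$. They converge to $2Q_j$ in $L_2$. Apply the finite-dimensional bound with $2t$ and $4\varepsilon$, and let $N\to\infty$. $\square$

### A.3. Gaussian surface area.

Following Nazarov [21], we compare the boundary with the Gaussian volume swept out by its outer normal segments. The new step is to regard the density along a normal segment as an entire function and to bound its growth on average.

Let $p$ have degree at most $d$, and let $V=\{y:p(y)=0,\ \nabla p(y)\ne0\}$. For $y\in V$, put $\mathbf n=\nabla p/|\nabla p|$ and $w=\langle y,\mathbf n\rangle$. Let $\mathcal K$ be the restriction of the quadratic form $\nabla^2p/|\nabla p|$ to $\mathbf n^\perp$, with eigenvalues $\kappa_1,\dots,\kappa_{N-1}$. Define

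$$f_y(z)=e^{-wz}\prod_{i=1}^{N-1}(1+\kappa_iz),\qquad M_y(T)=\max_{z\in\mathbb C,\ |z|\le T}|f_y(z)|.$$

Replacing $p$ by $-p$ changes $f_y(z)$ into $f_y(-z)$ and leaves $M_y$ unchanged.

LEMMA 2. *For every integer $r\ge0$,*

$$\int_V|f_y^{(r)}(0)|\,\sigma(dy)\le\frac{d(d+1)^r}{\sqrt{2\pi}}\,2^{r/2}\,\Gamma(r/2+1).\tag{12}$$

*Consequently, $\int_VM_y(T)\,\sigma(dy)\le d\,e^{4d^2T^2}$ for every $T>0$.*

REMARK 2. The case $r=0$ is Kane's theorem [15], which he proved by restricting $p$ to a random circle. We use random spheres of every dimension. The link between such sections and the coefficients of tube formulas underlies Taylor's Gaussian kinematic formula [25]. Bounding curvature integrals by Bézout's theorem is also a classical idea, used for tubes around real varieties by Lotz [28].

PROOF OF LEMMA 2. The proof has three steps. Write $\omega_r$ for the area of the unit sphere $\mathbb S^r$. Empty determinants equal one.

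*Step* 1. Let $W$ be an $(N-1)\times r$ matrix of independent standard normal variables. By the Cauchy–Binet formula, a principal minor of order $j$ of $W^T\mathcal KW$ has mean $j!\,e_j(\kappa)$, where $e_j$ is the $j$th elementary symmetric polynomial. Therefore

$$E\det(W^T\mathcal KW-wI_r)=\sum_{j=0}^r\binom rj(-w)^{r-j}j!\,e_j(\kappa)=f_y^{(r)}(0).\tag{13}$$

*Step* 2. Fix an $N\times(r+2)$ matrix $G$. Put $P(u)=p(Gu)$, and let $\nabla_{\mathbb S}P=\nabla P-\langle\nabla P,u\rangle u$ be its gradient on $\mathbb S^{r+1}$. The set

$$\mathcal M_G=\{u\in\mathbb S^{r+1}:P(u)=0,\ \nabla_{\mathbb S}P(u)\ne0\}$$

is a manifold of dimension $r$. Its Gauss map is $\nu=\nabla_{\mathbb S}P/|\nabla_{\mathbb S}P|$, and the differential of $\nu$ is the shape operator $\mathrm{II}$. We claim that

$$\int_{\mathcal M_G}|\det\mathrm{II}|\le\omega_r\,d(d+1)^r.\tag{14}$$

On the open subset where $\det\mathrm{II}\ne0$, the map $\nu$ is an immersion into $\mathbb S^{r+1}$. The left side of (14) is the volume of its image, counted with multiplicity. By the spherical Crofton formula [12], this volume is $\omega_r/2$ times the expected number of points $u$ in this subset with $\nu(u)\in\Lambda$, where $\Lambda$ is a uniformly random two-dimensional subspace.

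For almost every $\Lambda$, the immersion is transverse to the circle $\Lambda\cap\mathbb S^{r+1}$. Each point being counted is then a nondegenerate solution of

$$|u|^2=1,\qquad P(u)=0,\qquad\operatorname{proj}_{\Lambda^\perp}\{\nabla P(u)-\langle\nabla P(u),u\rangle u\}=0.$$

Indeed, the first two equations have independent differentials with common kernel $T_u\mathcal M_G$. Transversality says that the differential of the last $r$ equations is invertible on that kernel. The degrees of the equations are at most $2,d,d+1,\dots,d+1$. By Bézout's theorem, there are at most $2d(d+1)^r$ nondegenerate solutions. This proves (14).

*Step* 3. Now let $G$ have independent standard normal entries. Apply the coarea formula to the two projections of the hypersurface $\{(G,u):Gu\in V\}$. The gradient of $p(Gu)$ with respect to $G$ has norm $|\nabla p(Gu)|$, and $Gu$ is standard normal for each $u\in\mathbb S^{r+1}$. We obtain

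$$E\int_{\mathcal M_G}|\det\mathrm{II}|=\int_{\mathbb S^{r+1}}\int_VE\Big[\frac{|\nabla_{\mathbb S}P(u)|}{|\nabla p(y)|}\,|\det\mathrm{II}|\ \Big|\ Gu=y\Big]\sigma(dy)\,du.\tag{15}$$

By rotation invariance, we may take $u$ to be the first coordinate vector. Then $G=(y,\Xi)$, where $\Xi$ is an $N\times(r+1)$ standard normal matrix. Put $\zeta=\Xi^T\mathbf n$. The spherical gradient and Hessian of $P$ at $u$ are

$$|\nabla p(y)|\,\zeta\qquad\text{and}\qquad\Xi^T\nabla^2p(y)\,\Xi-|\nabla p(y)|\,wI.$$

The tangent space of $\mathcal M_G$ is $\zeta^\perp$, and $\Xi$ maps it into $\mathbf n^\perp$. The projection of $\Xi$ onto $\mathbf n^\perp$ is independent of $\zeta$. Thus, in an orthonormal basis of $\zeta^\perp$ that depends only on $\zeta$,

$$\mathrm{II}=|\zeta|^{-1}(W^T\mathcal KW-wI_r),$$

where $W$ is as in Step 1 and is independent of $\zeta$.

Polar coordinates in $\mathbb R^{r+1}$ give $E|\zeta|^{1-r}=(2\pi)^{-(r+1)/2}\omega_r$. Combining (13), (14) and (15), we find

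$$\omega_{r+1}(2\pi)^{-(r+1)/2}\,\omega_r\int_V|f_y^{(r)}(0)|\,\sigma(dy)\le\omega_r\,d(d+1)^r.$$

Since $\omega_{r+1}=2\pi^{r/2+1}/\Gamma(r/2+1)$, this is (12).

For the last assertion, let $\chi$ be the length of a standard normal vector in $\mathbb R^2$. Then $E\chi^r=2^{r/2}\Gamma(r/2+1)$, and $Ee^{a\chi}\le e^{a^2}Ee^{\chi^2/4}=2e^{a^2}$. Summing the Taylor series of $f_y$ gives

$$\int_VM_y(T)\,\sigma(dy)\le\frac d{\sqrt{2\pi}}\,Ee^{(d+1)T\chi}\le d\,e^{4d^2T^2}.\qquad\square$$

The next lemma is a standard minimum modulus estimate.

LEMMA 3. *Let $f$ be entire with $f(0)=1$, and suppose that all its zeros in $|z|<T$ are real and negative. Put $M=\max_{|z|\le T}|f(z)|$. Then $|f(t)|\ge M^{-4t/T}$ for $0\le t\le T/2$.*

PROOF. List these zeros, with multiplicity, as $-a_1,\dots,-a_k$. Put

$$B(z)=\prod_{i=1}^k\frac{T(z+a_i)}{T^2+a_iz}.$$

Then $|B|=1$ on $|z|=T$, and $B$ is positive and nondecreasing on $[0,T)$. The function $F=f/B$ is holomorphic on the closed disc and has no zeros in the open disc. It satisfies $|F|\le M$ and $|F(0)|=1/B(0)\ge1$.

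Apply Harnack's inequality to the nonnegative harmonic function $\log(M/|F|)$. With $\beta=(T+t)/(T-t)$, it gives

$$\log|F(t)|\ge\beta\log|F(0)|-(\beta-1)\log M\ge\log|F(0)|-(\beta-1)\log M.$$

Since $B(t)\ge B(0)$, we get $|f(t)|\ge M^{-(\beta-1)}$. Finally, $M\ge1$ and $\beta-1\le4t/T$. $\square$

PROOF OF THEOREM 4. We may assume that $N\ge2$, by replacing $E$ with $E\times\mathbb R$ if necessary. Replace each $p_j$ by its square-free part. Its singular zeros then form a set of dimension at most $N-2$, which we discard. Let $V_j$ be its set of regular zeros. We also discard the points of $E\cap V_j$ that are not density points of $E\cap V_j$ in $V_j$. All discarded sets are $\sigma$-null.

Consider a remaining point $y\in E\cap V_j$. A ball of radius $R$ that touches $y$ and avoids $E$ must be tangent to $V_j$. Otherwise, it would contain a part of $V_j$ of positive density at $y$. After changing the sign of $p_j$ if necessary, its center is $y+R\mathbf n$.

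Near $y$, the hypersurface consists of the points

$$y+v-\{\tfrac12\mathcal K(v,v)+o(|v|^2)\}\mathbf n,\qquad v\perp\mathbf n.$$

If some $\kappa_i<-1/R$, the ball would again contain a part of $V_j$ of positive density at $y$. Therefore

$$\kappa_i\ge-1/R\qquad\text{for every }i.\tag{16}$$

Assign to each remaining point the first index $j$ and sign for which $y\in V_j$ and $\operatorname{dist}(y+R\mathbf n,E)\ge R$. This is a Borel choice, and it defines $\mathbf n(y)$, $f_y$ and $M_y$ almost everywhere on $E$.

For $0<t<R$, the point $y$ is the unique nearest point of $E$ to $y+t\mathbf n(y)$. The map $(y,t)\mapsto y+t\mathbf n(y)$ is therefore injective. By (16), its Jacobian is $\prod_i(1+t\kappa_i)>0$. Also, $\varphi(y+t\mathbf n)=\varphi(y)e^{-tw-t^2/2}$. The area formula gives

$$\int_0^Re^{-t^2/2}\int_Ef_y(t)\,\sigma(dy)\,dt\le1.\tag{17}$$

Put $s=\sigma(E)$, $\ell=\log2m$ and $T=\min\{R,\sqrt\ell/d\}$. Lemma 2 shows that $s$ is finite. If $s\le d$, there is nothing to prove, so suppose that $s>d$. Applying Lemma 2 to each of the $m$ polynomials yields

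$$\frac1s\int_EM_y(T)\,\sigma(dy)\le\frac{md}s\,e^{4\ell}\le e^{5\ell}.$$

The zeros of $f_y$ are the numbers $-1/\kappa_i$ with $\kappa_i\neq0$. By (16), those in $|z|<T$ are negative. Lemma 3 and Jensen's inequality now give

$$\frac1s\int_Ef_y(t)\,\sigma(dy)\ge\frac1s\int_EM_y(T)^{-4t/T}\,\sigma(dy)\ge e^{-20\ell t/T},\qquad0\le t\le T/2.$$

Let $t_0=T/(20\ell)$. Then $t_0\le T/2$ and $t_0\le1/(20\sqrt{\log2})<0.07$. Restricting (17) to $t\le t_0$ gives $st_0e^{-1-t_0^2/2}\le1$. Hence $s\le3/t_0=60\ell/T$, which is the asserted bound. $\square$
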